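\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newenvironment{proof}[1]{\par\noindent\textit{Proof#1.}\ }{\hspace*{\fill}$\Box$\par\medskip}

\title{Ornstein--Zernike asymptotics by the renewal method.\\ Application to the XY, Heisenberg and $O(4)$ models.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.} {\small\it Consider the spin $O(N)$ model on $\Z^d$, with $d\ge2$ and $N\in\{2,3,4\}$. We prove that its two-point function obeys the Ornstein--Zernike formula, uniformly in the direction, at every temperature at which the susceptibility is finite. The inverse correlation length is then an analytic and strictly convex norm. We write the two-point function as the potential of a non-centered random walk, and we estimate this potential by the Fourier method of Babillot and of Guibourg and Herv\'e. No monotonicity in the coupling constants is used.}

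\section{Introduction}
Let $(S_x)_{x\in\Z^d}$, $d\ge2$, be the spin $O(N)$ model at inverse temperature $\beta$. The spins lie on the unit sphere of $\R^N$, and their formal weight is $\exp(\beta\sum_{uv}S_u\cdot S_v)$, the sum running over the edges of $\Z^d$. The \emph{massive phase} is the set of $\beta$ for which the two-point function $G(x):=\la S_0\cdot S_x\ra$ is summable. In this phase the theory of Ornstein and Zernike \cite{oz} predicts that
\begin{equation}\label{OZ}
G(x)=\frac{\Psi(x/|x|)}{|x|^{(d-1)/2}}\;e^{-\nu(x)}\,\big(1+o(1)\big)\qquad\text{as }|x|\to\infty,
\end{equation}
for some norm $\nu$ and some positive function $\Psi$. Three cases have to be distinguished.\\[0.12cm]
{\it 1. $N=1$ (Ising model). Formula (\ref{OZ}) is known for all $\beta<\beta_c$ \cite{civ03}.\\[0.1cm]
2. $N=2$ (XY model). The massive phase is an interval $(0,\beta_c)$. In the plane, $\beta_c$ is the Berezinskii--Kosterlitz--Thouless point.\\[0.1cm]
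3. $N\ge3$ (Heisenberg model when $N=3$). In the plane, the massive phase is predicted to contain every temperature.}\\[0.12cm]
For $N\ge2$, as far as we know, (\ref{OZ}) has only been obtained at high temperature. We prove it in the whole massive phase for $N=2,3,4$ (Theorem~\ref{th-ON}). Since (\ref{OZ}) implies that $G$ is summable, the assumption on $\beta$ cannot be weakened.

We first fix some notation, then we review earlier work and describe the method.

\smallskip
\noindent - $|\cdot|$ is the Euclidean norm, and $B(y,\rho)$ is the closed ball with center $y$ and radius $\rho$.\\
- An edge is \emph{inside} $D\subset\Z^d$ if both its ends are in $D$, and $\partial D$ is the set of edges with exactly one end in $D$.\\
- $*$ is the convolution on $\Z^d$, and $\la F;F'\ra$ is a covariance.\\
- $C$ and $c$ are positive constants which may change from line to line.

\medskip
\noindent{\it Ornstein--Zernike theory for discrete models.}\\[0.1cm]
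The first proofs of (\ref{OZ}) in general dimension were perturbative, see \cite{pl,bf} and the survey \cite{ov-survey}. The non-perturbative theory in arbitrary directions covers subcritical percolation \cite{ci}, the Ising model above $T_c$ \cite{civ03}, subcritical random-cluster and Potts models \cite{civ08}, and the Ising model in a field \cite{ott}. Supercritical percolation in dimension $d\ge3$ was treated very recently \cite{ak,fh}. In all these works a long path or cluster is cut into small pieces which form a renewal structure. For spin systems, two steps rely on monotonicity in the couplings or in the boundary conditions. The first shows that long pieces are rare, and the second that distant pieces interact weakly.

\medskip
\noindent{\it Continuous spins.}\\[0.1cm]
For $N=2$, monotonicity in the couplings is given by Ginibre's inequality \cite{gin}. We know of no such result for $N\ge3$. What is available for $N\le4$ is a negative correlation between different components of the spins \cite{dun,kpv}. It implies a Gaussian inequality \cite{bri} and Simon's inequality \cite{as,sim}, hence exponential decay in the massive phase. It does not say that weakening some couplings decreases the correlations. The rate of decay of the planar $O(4)$ model at low temperature is the subject of the recent preprint \cite{oai}, which we do not use. Our concern is the prefactor in (\ref{OZ}).

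\medskip
\noindent{\it Fourier techniques in renewal theory.}\\[0.1cm]
The power $(d-1)/2$ in (\ref{OZ}) is that of the renewal theorem for non-centered random walks \cite{ns}. Following Babillot \cite{bab}, Guibourg and Herv\'e \cite{gh} showed that this theorem only depends on the form of a Fourier transform, which has to be
\[
\frac{L(k)}{1-\lambda(k)}+\text{a regular term}.
\]
The denominator behaves like $-ik_1+|k'|^2$, where $k_1$ is the coordinate along the drift. They invert it by means of a dyadic decomposition adapted to this parabolic scaling. Our approach is to show that the exponentially tilted two-point function has a Fourier transform of this form.

\medskip
\noindent{\it Plan of the paper.}\\[0.1cm]
Section~\ref{s-fourier} derives (\ref{OZ}) from a general hypothesis, called $\cR$, by the method of \cite{bab,gh}. Section~\ref{s-ON} verifies this hypothesis for the $O(N)$ models, starting from the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{bfs}. We borrow cone points from \cite{ci,civ08}, the counting of local modifications from Kesten's pattern theorem \cite{kes}, and random memories from \cite{cff,ov}.

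Two arguments take the place of monotonicity. First, the weight of the walks which contain prescribed sub-walks is bounded in terms of these sub-walks alone, because spins have length one (Lemma~\ref{l-extract}). This shows that a long walk is mostly made of a single strand. Second, the walk weakens the couplings it meets, but there are many straight stretches along which it hardly does so. Correlations decay across these stretches (Proposition~\ref{p-memory}). The correlation inequalities are proved in Appendix~\ref{A}, and the two key propositions in Appendix~\ref{B}.

\section{Ornstein--Zernike asymptotics under a renewal hypothesis (Fourier method)}\label{s-fourier}
Let $d\ge2$ and let $g:\Z^d\to[0,\infty)$ be even. We denote by $\cK$ the closure of the convex set $\{\theta\in\R^d:\sum_xg(x)e^{\theta\cdot x}<\infty\}$, and we put $\nu(x):=\sup_{\theta\in\cK}\theta\cdot x$.

\medskip
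\noindent{\bf Hypothesis $\cR$.} {\it The set $\cK$ is compact and $0$ is in its interior. For each $t\in\partial\cK$ there exist $\varepsilon>0$ and nonnegative functions $a,b,f$ on $\Z^d$ such that:

(i) $g=a+b*\sum_{n\ge0}f^{*n}$;

(ii) $\sum_x(a+b+f)(x)\,e^{t\cdot x+\varepsilon|x|}<\infty$;

(iii) $b\neq0$, the support of $f$ generates the group $\Z^d$, and $t\cdot x>0$ on this support.}

\begin{theo}\label{th-ren}
Under Hypothesis $\cR$, the boundary $\partial\cK$ is an analytic hypersurface with positive curvature, and $\nu$ is a strictly convex norm, analytic on $\R^d\setminus\{0\}$. There is a positive analytic function $\Psi$ on the unit sphere such that
\[
g(x)=\Psi(x/|x|)\,|x|^{-(d-1)/2}e^{-\nu(x)}\big(1+o(1)\big)\qquad\text{as }|x|\to\infty .
\]
\end{theo}

This statement is essentially classical \cite{ns,ci}. We give the proof, in the manner of \cite{gh}, because we need a lattice version which is uniform in the direction.

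\subsection{Reduction to a Fourier integral}
Fix $t\in\partial\cK$ and set $F(\theta):=\sum_xf(x)e^{\theta\cdot x}$. For $|\theta-t|<\varepsilon$, the series $\sum_xg(x)e^{\theta\cdot x}$ converges if and only if $F(\theta)<1$. Hence $F(t)=1$. By (iii), $\nabla F(t)\ne0$ and the Hessian of $F$ is positive definite. So $\cK$ coincides with $\{F\le1\}$ near $t$. This proves the assertion on $\partial\cK$. It follows that the outer normal is an analytic diffeomorphism from $\partial\cK$ onto the sphere, and that $\nu(x)=\theta\cdot x$, where $\theta$ is the point with normal $x/|x|$. The assertions on $\nu$ follow.

By compactness, it is enough to consider those $x$ for which $\theta$ lies in a small compact neighborhood of $t$ in $\partial\cK$. All estimates below are uniform in such $\theta$. Put
\[
\vec m:=\nabla F(\theta),\quad \Sigma:=\mathrm{Hess}\,F(\theta),\quad \lambda(k):=F(\theta+ik),\quad L(k):=\sum_yb(y)e^{(\theta+ik)\cdot y},
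\]
and write $x=\tau\vec m$. By (iii), $\lambda(k)\neq1$ for $k\in[-\pi,\pi]^d\setminus\{0\}$. Near $0$, Taylor's formula gives $|1-\lambda(k)|\ge c(|\vec m\cdot k|+|k|^2)$. Thus $1/(1-\lambda)$ is integrable. Since $|1-s\lambda|\ge|1-\lambda|/2$ for $0\le s\le1$, Abel summation yields
\begin{equation}\label{inversion}
e^{\nu(x)}g(x)=e^{\theta\cdot x}a(x)+(2\pi)^{-d}\int_{[-\pi,\pi]^d}\frac{L(k)}{1-\lambda(k)}\,e^{-ik\cdot x}\,dk .
\end{equation}
Write $\xi=(\xi_1,\xi')\in\R\times\R^{d-1}$ and set $\alpha:=1/(\vec m\cdot\Sigma^{-1}\vec m)$. Let $T$ be a matrix whose first column is $\alpha\Sigma^{-1}\vec m$ and whose other columns form a $\Sigma$-orthonormal basis of $\vec m^\perp$. Then
\[
\vec m\cdot T\xi=\xi_1,\qquad T\xi\cdot\Sigma T\xi=\alpha\xi_1^2+|\xi'|^2,\qquad|\det T|=(\alpha/\det\Sigma)^{1/2}.
\]
Let $\chi$ be smooth, supported in a small ball, and equal to $1$ near $0$. We split the integral in (\ref{inversion}) by means of $\chi(T^{-1}k)$.

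\subsection{Study of the error terms}
The term $e^{\theta\cdot x}a(x)$ is exponentially small by (ii). The function $(1-\chi\circ T^{-1})L/(1-\lambda)$ is smooth on the torus, with uniformly bounded derivatives of each order. Its contribution is therefore $O(|x|^{-d})$.

\subsection{Study of the main part}
Define $w(\xi):=-i\xi_1+|\xi'|^2/2$, the dilations $D_\rho\xi:=(\rho^2\xi_1,\rho\xi')$, and
\[
q_\rho(\xi):=\rho^2\,\frac{\chi(D_\rho\xi)\,L(TD_\rho\xi)}{1-\lambda(TD_\rho\xi)} .
\]
With $\rho=\tau^{-1/2}$, the remaining part of (\ref{inversion}) equals
\[
(2\pi)^{-d}\,|\det T|\,\tau^{-(d-1)/2}\int_{\R^d}q_\rho(\xi)e^{-i\xi_1}d\xi .
\]
Let $\psi:=\chi-\chi\circ D_2$. This function has compact support in $\R^d\setminus\{0\}$, and $\sum_{j\le J}\psi(D_{2^{-j}}\xi)=\chi(D_{2^{-J}}\xi)$ for $\xi\ne0$. The last integral is thus the sum over $j\in\Z$ of
\[
A_j(\rho):=2^{j(d-1)}\int_{\R^d}\psi(\xi)\,q_{2^j\rho}(\xi)\,e^{-i4^j\xi_1}d\xi .
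\]
The function $\psi q_\rho$ vanishes for large $\rho$. For the other values of $\rho$, on its support, $\rho^{-2}(1-\lambda(TD_\rho\xi))$ is bounded away from $0$ and has bounded derivatives in $\xi_1$. Hence the derivatives of $\psi q_\rho$ in $\xi_1$ are bounded uniformly in $\rho>0$. Integrating by parts $d$ times when $j\ge0$, we obtain $|A_j(\rho)|\le C2^{-|j|}$.

Moreover $\psi q_\rho\to L(0)\psi/w$ uniformly as $\rho\to0$. By dominated convergence,
\[
\lim_{\rho\to0}\sum_jA_j(\rho)=L(0)\lim_{J\to\infty}\int_{\R^d}\frac{\chi(D_{2^{-J}}\xi)}{w(\xi)}\,e^{-i\xi_1}d\xi .
\]
Now $1/w=\int_0^\infty e^{-uw}du$ is the Fourier transform of the heat kernel
\[
H(z):=1_{z_1>0}\,(2\pi z_1)^{-(d-1)/2}e^{-|z'|^2/(2z_1)}.
\]
So the last integral is $(2\pi)^d$ times the value at $(1,0)$ of the convolution of $H$ with a Schwartz approximate identity. It converges to $(2\pi)^dH(1,0)$. Since $\tau=|x|/|\vec m|$, Theorem~\ref{th-ren} follows, with
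\[
\Psi\big(\vec m/|\vec m|\big)=L(0)\,\big(|\vec m|/2\pi\big)^{(d-1)/2}\big(\det\Sigma\cdot(\vec m\cdot\Sigma^{-1}\vec m)\big)^{-1/2}.
\]
This expression is positive and analytic in $\theta$. \hfill$\Box$

\section{Application to the spin $O(N)$ models}\label{s-ON}
From now on $N\in\{2,3,4\}$. On a finite graph with couplings $J_{uv}\ge0$, the model has a density proportional to $\exp(\sum_{uv}J_{uv}S_u\cdot S_v)$ with respect to the product of the uniform measures on the sphere. Let $\la\cdot\ra$ be a weak limit of these measures, with $J\equiv\beta>0$, along a sequence of discrete tori increasing to $\Z^d$. We write $g(x):=\la S^1_0S^1_x\ra=G(x)/N$.

\medskip
\noindent{\bf Hypothesis (H).} {\it The susceptibility $\sum_xG(x)$ is finite.}

\begin{theo}\label{th-ON}
Let $d\ge2$ and $N\in\{2,3,4\}$. Under Hypothesis {\bf (H)}, the function $g$ satisfies Hypothesis~$\cR$. Consequently (\ref{OZ}) holds, where $\nu$ is a strictly convex norm, analytic away from $0$, and $\Psi$ is positive and analytic.
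\end{theo}

We assume {\bf (H)} in the rest of the paper.

\subsection{Models with weakened couplings}
The inequalities of the next lemma go back to \cite{dun,kpv,bri,as}. They are proved in Appendix~\ref{A}.

\begin{lem}\label{l-ineq}
On a finite graph with couplings $J\ge0$, put $g(y,z):=\la S^1_yS^1_z\ra$. For a set $B$ of vertices, let $\mu_B(y)$ be the expectation of $S^1_y$ when all the spins outside $B$ are fixed to $(1,0,\dots,0)$. Then
\begin{equation}\label{gauss}
|\la S_y\cdot S_z\,;\,S_{y'}\cdot S_{z'}\ra|\le N^2\big(g(y,y')g(z,z')+g(y,z')g(z,y')\big),
\end{equation}
and for $y\in B$, $z\notin B$,
\begin{eqnarray}
&&g(y,z)\le\sum_{u\in B,\,v\notin B}J_{uv}\,g(y,u)\,g(v,z),\label{simon}\\
&&g(y,z)\le\mu_B(y)\le\sum_{u\in B,\,v\notin B}J_{uv}\,g(y,u).\label{ward}
\end{eqnarray}
\end{lem}

On $\Z^d$, a \emph{coupling} will be a function $J$ from the edges to $[0,\beta]$ which equals $\beta$ outside a finite set. We put $W_J:=\exp\sum_{uv}(J_{uv}-\beta)S_u\cdot S_v$ and
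\[
R(J):=\la W_J\ra,\qquad\la F\ra_J:=\la FW_J\ra/R(J),\qquad g_J(y,z):=\la S^1_yS^1_z\ra_J .
\]
These are limits of the corresponding quantities on tori, so Lemma~\ref{l-ineq} applies to $g_J$ when $B$ is finite. If $J^s:=(1-s)J^0+sJ^1$, then
\begin{equation}\label{interp}
\log\frac{R(J^1)}{R(J^0)}=\int_0^1\sum_{uv}(J^1-J^0)_{uv}\,\la S_u\cdot S_v\ra_{J^s}\,ds .
\end{equation}

\begin{lem}\label{l-decay}
There is $\delta\in(0,1)$ with the following property. Call an edge \emph{weak} if $J_{uv}<(1-\delta)\beta$, and let $d_J(y)$ be the distance from $y$ to the ends of weak edges. Then, for every coupling $J$,
\[
g_J(y,z)\le C\exp\big(-c\min\{|y-z|,d_J(y)\}\big).
\]
\end{lem}
\begin{proof}{}
Let $\Lambda_K:=[-K,K]^d\cap\Z^d$. For $J\equiv\beta$, {\bf (H)} gives a $K$ for which the last sum in (\ref{ward}), with $B=\Lambda_K$ and $y=0$, is less than $1$. Iterating (\ref{simon}), we see that $g$ decays exponentially. By (\ref{ward}), so does $\mu_{\Lambda_K}(0)$ as $K\to\infty$.

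Fix $K$ with $\beta|\partial\Lambda_{K+1}|\,\mu_{\Lambda_K}(0)\le1/4$. The quantity $\mu_{\Lambda_K}(0)$ is a continuous function of finitely many couplings. So there is $\delta$ such that the same bound holds with $1/2$ in place of $1/4$ whenever no edge meeting $\Lambda_K$ is weak.

Suppose that no edge meeting $y+\Lambda_K$ is weak, and that $z\notin y+\Lambda_{K+1}$. Use (\ref{simon}) with $B=y+\Lambda_{K+1}$, and bound $g_J(y,u)$ by the first inequality of (\ref{ward}) in $y+\Lambda_K$. This gives $g_J(y,z)\le\frac12\max_{v\in y+\Lambda_{K+2}}g_J(v,z)$. Iterate.
\end{proof}

\begin{lem}\label{l-screen}
Let $D$ be finite, let $y,z\in D$, and let $J,J'$ agree on the edges inside $D$. Suppose that $g_{J''}(u,v)\le\eta$ for $u\in\{y,z\}$, for every end $v$ of an edge of $\partial D$, and for every coupling $J''$ which agrees with $J$ inside $D$. Then
\[
|\la S_y\cdot S_z\ra_J-\la S_y\cdot S_z\ra_{J'}|\le C\eta\,|\partial D|.
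\]
\end{lem}
\begin{proof}{}
Multiply the couplings on $\partial D$ by $s\in[0,1]$. At $s=0$ both expectations are equal to the expectation in $D$ with free boundary condition. By (\ref{gauss}), their derivatives in $s$ are bounded by $C\eta|\partial D|$.
\end{proof}

A \emph{radius field} is a function $r:\Z^d\to[0,1]$ equal to $1$ outside a finite set, called its support. It defines the coupling $J^r_{uv}:=\beta r_ur_v$, and we write $R(r):=R(J^r)$. By (\ref{interp}),
\begin{equation}\label{lip}
\text{changing $r$ at one vertex changes $\log R(r)$ by at most $2d\beta$.}
\end{equation}

\begin{lem}\label{l-decouple}
Let $\rho$ be large enough. If the support $V$ of $r$ has at most $\rho^2$ points and is at distance at least $\rho$ from the support of $r'$, then $R(rr')\le2R(r)R(r')$.
\end{lem}
\begin{proof}{}
Write $\log(R(rr')/R(r'))$ and $\log R(r)$ by (\ref{interp}). The two sums run over the at most $2d\rho^2$ edges which meet $V$, with the same coefficients. The two interpolating couplings agree inside $D:=\{y:\mathrm{dist}(y,V)<\rho\}$.

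Let $J''$ agree with them inside $D$, let $u$ be within distance $1$ of $V$, and let $v$ be an end of an edge of $\partial D$. Apply (\ref{simon}) with $B:=\{y:\mathrm{dist}(y,V)\le\rho/2\}$. Each end $y$ of an edge of $\partial B$ satisfies $d_{J''}(y)\ge\rho/3$ and $|y-u|\ge\rho/3$. Lemma~\ref{l-decay} then gives $g_{J''}(u,v)\le C\rho^{d+2}e^{-c\rho}$. By Lemma~\ref{l-screen}, the two logarithms differ by a quantity which tends to $0$ as $\rho\to\infty$.
\end{proof}

\subsection{The random walk representation}
We recall the representation of \cite{bfs} in a form adapted to spins of fixed length. Let $m_0$ be the Dirac mass at $1$, and for $k\ge1$ let
\[
m_k(dr):=\frac1{(k-1)!}\Big(\frac{1-r^2}2\Big)^{k-1}r^{N-1}\,dr\quad\text{on }[0,1].
\]
The mass of $m_k$ is at most $1/k!$. Let $\sigma_k$ be the rotation invariant measure on $\R^N$ with radial part $m_k$. For a smooth function $F$ on $\R^N$ we have $\int S^1F\,d\sigma_k=\int\partial_1F\,d\sigma_{k+1}$. This is the divergence theorem if $k=0$, and an integration by parts otherwise.

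For a finitely supported $n:\Z^d\to\N$ and a polynomial $F$ in the spins, define
\[
[F]_n:=\int R(r)\,\big\la F\big((r_yS_y)_y\big)\big\ra_{J^r}\prod_ym_{n(y)}(dr_y),\qquad Z(n):=[1]_n .
\]
On a torus, this amounts to integrating each spin $S_y$ against $\sigma_{n(y)}$. Hence, on tori and in the limit,
\begin{equation}\label{ibp}
[S^1_yF]_n=\Big[\frac{\partial F}{\partial S^1_y}\Big]_{n+1_y}+\beta\sum_{z\sim y}[S^1_zF]_{n+1_y}.
\end{equation}
If $F$ is a monomial, then $0\le[F]_n\le Z(n)$. The lower bound is Griffiths' first inequality, obtained by expanding the exponential.

For a nearest-neighbor walk $\omega$ with $|\omega|\ge0$ steps, let $n_\omega(y)$ be the number of its visits to $y$. Its \emph{weight} is $p(\omega):=\beta^{|\omega|}Z(n_\omega)$. Iterate (\ref{ibp}) and discard the remainder, which is nonnegative. For any points $y_1,\dots,y_{2k}$, not necessarily distinct, we obtain
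\begin{equation}\label{pairing}
\sum_{\text{pairings}}\ \sum_{\omega_1,\dots,\omega_k}\beta^{\sum|\omega_i|}\,Z\Big(n+\sum_in_{\omega_i}\Big)\le[S^1_{y_1}\cdots S^1_{y_{2k}}]_n\le Z(n).
\end{equation}
Here the first sum is over the pairings of the $2k$ indices, and $\omega_i$ joins the two points of the $i$-th pair.

\begin{lem}\label{l-extract}
Let $\pi_1,\dots,\pi_k$ be walks at mutual distance at least $2$ which visit neither $y$ nor $z$. The total weight of the walks from $y$ to $z$ which contain every $\pi_i$ as a sub-walk, in any order, is at most
\[
(2d\beta)^{2k}\,\beta^{\sum|\pi_i|}\,Z\Big(\sum_in_{\pi_i}\Big).
\]
\end{lem}
\begin{proof}{}
Remove one occurrence of each $\pi_i$, together with the step before it and the step after it. There are $(2d)^{2k}$ choices for these steps. What remains is a family of $k+1$ walks which pair up $y$, $z$ and the $2k$ outer ends of the removed steps. These data determine the original walk. Apply (\ref{pairing}) with $n=\sum n_{\pi_i}$.
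\end{proof}

\begin{lem}\label{l-length}
The total weight of the $n$-step walks starting at $0$ is at most $Ce^{-cn}$. Moreover $g(x)=\sum_{\omega:0\to x}p(\omega)$.
\end{lem}
\begin{proof}{}
Suppose that $\omega$ visits at most $\varepsilon n$ distinct vertices. The multinomial formula gives $\prod_y1/n_\omega(y)!\le(\varepsilon n)^{n+1}/(n+1)!\le(e\varepsilon)^{n+1}$. By (\ref{lip}), $p(\omega)\le\beta^ne^{2d\beta\varepsilon n}(e\varepsilon)^{n+1}$. Fix $\varepsilon$ so small that these walks have total weight at most $Ce^{-n}$.

For the other walks, fix the endpoint $z$, and partition $\Z^d$ into cubes of side $K$. Let $Q^+$ be the cube of side $3K$ concentric with $Q$. The walk meets all the cubes of a connected family of $n':=\lceil\varepsilon n/K^d\rceil$ cubes containing the origin. There are at most $C^{n'}$ such families. Each contains $k\ge cn'-C$ cubes $Q$ for which the $Q^+$ are at mutual distance at least $2$ and avoid $0$ and $z$. These constants depend only on $d$.

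For each of the $k$ cubes, take the sub-walk which runs from the last entrance in $Q^+$ before the first visit to $Q$ up to that visit. Apply Lemma~\ref{l-extract}, then sum over these sub-walks one at a time, using the first inequality of (\ref{pairing}) for two points. The other sub-walks lie outside $Q^+$, so by Lemma~\ref{l-decay} each summation gives a factor at most $CK^{2d}e^{-cK}$. For $K$ large, the total is at most $Cn^de^{-n'}$. This proves the first assertion.

After $n+1$ applications of (\ref{ibp}) to $[S^1_0S^1_x]_0$, the remainder is at most $2d\beta$ times the total weight of the $n$-step walks. It therefore tends to $0$.
\end{proof}

Lemma~\ref{l-length} gives $c^{|x|+1}\le g(x)\le Ce^{-c|x|}$, where the lower bound comes from a shortest walk and (\ref{lip}). So $\cK$ is compact and $0$ is in its interior. From now on $t\in\partial\cK$ is fixed, and constants may depend on it. Since $st$ is interior to $\cK$ for $0<s<1$, and since $g$ is even,
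\begin{equation}\label{apriori}
g(x)\le C_s\,e^{-s|t\cdot x|}\qquad(0<s<1).
\end{equation}

We shall regard the radii as part of the walk. A \emph{decorated walk} is a pair $(\omega,r)$, with weight
\begin{equation}\label{decorated}
R(r)\cdot\beta^{|\omega|}\prod_ym_{n_\omega(y)}(dr_y).
\end{equation}

\subsection{Cuts, necks and the two key propositions}
Call $h(y):=t\cdot y/|t|$ the \emph{height} of $y$. Let $\be$ be a unit lattice vector of maximal height, so that $h(\be)\ge d^{-1/2}$. For a constant $M_0\ge\sqrt d$, consider the convex cone
\[
Y:=\{y\in\R^d:|y|\le2M_0\,h(y)\},
\]
which contains $\be$. A step of a walk from $z$ to $z+\be$ is a \emph{cut} if the part of the walk before it lies in $z-Y$ and the part after it lies in $z+\be+Y$.

Given $\ell\ge1$, a vertex $z$ is the center of a \emph{straight stretch} if the $2\ell$ steps leading from $z-\ell\be$ to $z+\ell\be$ are all cuts. For a decorated walk, such a stretch is a \emph{neck} if the radii at its $2\ell-1$ inner vertices are at least $1-\delta/2$, with $\delta$ as in Lemma~\ref{l-decay}. Necks are called disjoint if they have no common vertex.

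\begin{pro}\label{p-necks}
There exist $M_0$ and $M_1$ such that, for every $\ell$, there are $C,\varepsilon>0$ with the following property. The decorated walks from $0$ to $x$ which have more than $M_1|x|$ steps, or fewer than $\varepsilon|x|$ disjoint necks, have total weight at most $Ce^{-t\cdot x-\varepsilon|x|}$.
\end{pro}

We fix this value of $M_0$. Removing the cuts of a decorated walk splits it into \emph{pieces} $\gamma_0,\dots,\gamma_n$ with disjoint vertex sets. A piece may consist of a single vertex. A piece from $y$ to $z$ has no cut of its own. It lies in $y+Y$ unless it is the first one, and in $z-Y$ unless it is the last one. Conversely, since $Y$ is a convex cone containing $\be$, any sequence of such pieces can be joined by steps $\be$, and these steps are exactly the cuts of the resulting walk.

In (\ref{decorated}), everything except $R$ factorizes over the pieces and the cuts. For $R$ we write
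\begin{equation}\label{telescope}
R(\gamma_0\cdots\gamma_n)=R(\gamma_0)\prod_{k=1}^nq^k,\qquad q^k:=\frac{R(\gamma_0\cdots\gamma_k)}{R(\gamma_0\cdots\gamma_{k-1})}.
\end{equation}
For $0\le j<k$, let $y$ be the first vertex of $\gamma_{k-j}$ and define
\[
q^k_j:=\inf_P\frac{R(P\gamma_{k-j}\cdots\gamma_k)}{R(P\gamma_{k-j}\cdots\gamma_{k-1})},
\]
where $P$ ranges over all the radius fields supported in $y-\be-Y$. This is an upper semicontinuous function of the radii. It depends only on $\gamma_{k-j},\dots,\gamma_k$, up to a common translation. Set $q^k_k:=q^k$. Then $q_j^k$ is non-decreasing in $j$, and (\ref{lip}) gives
\begin{equation}\label{crude}
q^k_0/q^k\ge e^{-4d\beta(|\gamma_k|+1)}.
\end{equation}

\begin{pro}\label{p-memory}
There exists $\ell$ such that, for every $M$, there are $C,c>0$ with the following property. Let $0\le j<k$. Suppose that $\gamma_{k-j},\dots,\gamma_{k-1}$ contain $u$ disjoint necks, and that $\gamma_{k-j},\dots,\gamma_k$ make at most $M(u+1)$ visits in total. Then $q^k_j/q^k\ge1-Ce^{-cu}$.
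\end{pro}

Both propositions are proved in Appendix~\ref{B}. We fix this value of $\ell$. In both places where we count good indices, we shall use the following fact. If $x_1,\dots,x_n\ge0$, then
\begin{equation}\label{maximal}
\#\{i:\ x_i+\dots+x_{i+k-1}>Mk\text{ for some }k\}\le M^{-1}\sum_ix_i .
\end{equation}
Indeed, going from left to right, one covers these indices by disjoint intervals on which the mean exceeds $M$.

\subsection{Proof of Theorem~\ref{th-ON}}
\noindent{\scriptsize$\bullet$} {\it Random memories.} Given a decorated walk, let $\kappa_1,\dots,\kappa_n$ be independent random variables with $\P(\kappa_k\le j)=q^k_j/q^k$ for $0\le j\le k$. We say that $\gamma_k$ \emph{looks beyond} the cut preceding $\gamma_i$, where $1\le i\le k$, if $\kappa_k>k-i$. A cut is a \emph{regeneration} if no later piece looks beyond it.

In the joint weight of the walk and its memories, the factor $q^k$ of (\ref{telescope}) is replaced by $q^k_{\kappa_k}-q^k_{\kappa_k-1}$, with $q^k_{-1}:=0$. This factor depends only on $\gamma_{k-\kappa_k},\dots,\gamma_k$. So the joint weight factorizes over the blocks of pieces separated by regenerations.

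Let $b_-(x)$, $f(x)$ and $b_+(x)$ be the total weights of initial, intermediate and final blocks with displacement $x$. Each block includes the cut which follows it, if there is one. Let $a(x)$ be the weight of the configurations from $0$ to $x$ without regeneration, and put $b:=b_-*b_+$. By Lemma~\ref{l-length}, condition (i) of Hypothesis~$\cR$ holds.

\smallskip
\noindent{\scriptsize$\bullet$} {\it Condition (iii).} By (\ref{crude}), a single piece with memory $0$ has positive weight. Hence $b(\be)>0$ and $f(\be)>0$. Every intermediate block has positive height. Let $\be'\ne\pm\be$ be a unit lattice vector, and consider the walk made of $k$ steps $\be$, one step $\be'$, and $k$ steps $\be$. For $k$ large it splits into intermediate pieces. So $(2k+1)\be+\be'$ belongs to the group generated by the support of $f$, and this group is $\Z^d$.

\smallskip
\noindent{\scriptsize$\bullet$} {\it Condition (ii).} Fix a decorated walk from $0$ to $x$ with at most $M_1|x|$ steps and with $n\ge\varepsilon|x|$ disjoint necks. We claim that it has at most two regenerations with probability at most $Ce^{-c|x|}$.

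Let $\tau_1<\dots<\tau_n$ be the times at which these necks begin, and let $\tau_{n+1}:=|\omega|$. Call $i$ \emph{good} if $\tau_{i+k}-\tau_i\le Mk$ for all $k$, where $M:=2M_1/\varepsilon$. By (\ref{maximal}), at least $n/2$ indices are good.

Let $i$ be good and $u\ge0$. At most $M(u+1)$ pieces lie in the time interval $(\tau_{i+u},\tau_{i+u+1}]$. Each has at most $M(u+1)$ visits and is preceded by the necks $i+1,\dots,i+u-1$. By (\ref{crude}) and Proposition~\ref{p-memory}, applied with $2M$, each looks beyond the first cut of neck $i$ with probability at most
\[
\min\big\{1-e^{-4d\beta M(u+1)},\ Ce^{-cu}\big\}.
\]
Let $T_i-1$ be the smallest $u$ for which this happens, with $T_i:=\infty$ if there is none. By independence, $\P(T_i=\infty)\ge c_0>0$ and $\P(T_i=u)\le Ce^{-cu}$. So there is $\alpha>0$ such that
\[
\E[e^{\alpha T_i};\,T_i<\infty]\le1-c_0/2
\]
for all good $i$. If $T_i=\infty$, the first cut of neck $i$ is a regeneration. Otherwise we try again at the first good index which is at least $i+T_i$. The new attempt only involves memories which have not been examined.

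If none of $j$ consecutive good indices gives a regeneration, then some initial sequence of attempts fails with total duration at least $j$. This has probability at most $e^{-\alpha j}\sum_{k\ge1}(1-c_0/2)^k$. Dividing the good indices into three consecutive groups proves the claim.

The weight of the configurations from $0$ to $x$ with at most two regenerations is $(a+b+b*f)(x)$. By Proposition~\ref{p-necks} and the claim, it is at most $Ce^{-t\cdot x-\varepsilon|x|}+Ce^{-c|x|}g(x)$. By (\ref{apriori}) with $s$ close to $1$, this is at most $Ce^{-t\cdot x-c|x|}$. Since $f(x)\le(b*f)(x+\be)/b(\be)$, condition (ii) holds. Theorem~\ref{th-ON} now follows from Theorem~\ref{th-ren}. \hfill$\Box$

\medskip
\noindent{\it Further remarks.}\\
\indent Hypothesis {\bf (H)} enters only through the exponential decay of $\mu_{\Lambda_K}(0)$, which does not refer to any infinite volume state. By the first step in the proof of Lemma~\ref{l-decay}, this decay holds as soon as $G$ is summable in some translation invariant limit of free or periodic measures. In particular Theorem~\ref{th-ON} applies to the XY model for every $\beta<\beta_c$.

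The restriction $N\le4$ is used only in the proof of Lemma~\ref{l-ineq}. Theorem~\ref{th-ON} holds for every $N\ge2$ for which that lemma is true. We do not know whether it is true for $N\ge5$.

\appendix
\section{Proof of Lemma~\ref{l-ineq}}\label{A}
We use two classical results. The first concerns Ising and XY ferromagnets with spins $\xi_y$ and a nonnegative field along the first axis. For these models, the variables $\xi_y\cdot\xi_z$ and $\xi^1_y$ have nonnegative expectations and nonnegative covariances \cite{gin}. The second is the FKG inequality. If a positive density with respect to a product measure on a product of intervals has a logarithm with nonnegative mixed derivatives, then increasing functions are positively correlated \cite{fkg,pre}.

Add a term $\sum_yH_yS^1_y$, with $H\ge0$, to the exponent. Split $S=(U,V)\in\R^{N_1}\times\R^{N_2}$, where $N_1,N_2\in\{1,2\}$ and $U^1=S^1$. Write $U=\xi\cos\varphi$ and $V=\zeta\sin\varphi$, with $\varphi\in[0,\pi/2]$ and unit vectors $\xi,\zeta$.

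Given $\varphi$, the fields $\xi$ and $\zeta$ are independent Ising or XY ferromagnets. By the first result, the logarithm of the partition function of $\xi$ has nonnegative mixed derivatives in the variables $\cos\varphi_y$. The same holds for $\zeta$ in the variables $\sin\varphi_y$. Hence the law of $\varphi$ satisfies the FKG inequality.

Let $F$ and $F'$ be of the form $U_y\cdot U_z$ or $S^1_y$. Their conditional expectations are non-increasing in $\varphi$, and that of $V_y\cdot V_z$ is non-decreasing. Therefore
\begin{equation}\label{dunlop}
\la F;F'\ra\ge0,\qquad\la F;V_y\cdot V_z\ra\le0 .
\end{equation}

\noindent{\it Proof of (\ref{gauss}).} Take $H=0$. By $O(N)$ invariance,
\[
\la S^i_yS^j_zS^k_{y'}S^l_{z'}\ra=A_1\delta_{ij}\delta_{kl}+A_2\delta_{ik}\delta_{jl}+A_3\delta_{il}\delta_{jk},
\]
and $A_1,A_2,A_3\ge0$ by Griffiths' first inequality. The second inequality of (\ref{dunlop}) gives
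\begin{equation}\label{negative}
A_1=\la S^1_yS^1_zS^2_{y'}S^2_{z'}\ra\le g(y,z)g(y',z').
\end{equation}
In the same way $A_2\le g(y,y')g(z,z')$ and $A_3\le g(y,z')g(z,y')$. The first inequality of (\ref{dunlop}) gives $A_1+(A_2+A_3)/N_1\ge g(y,z)g(y',z')$. The covariance in (\ref{gauss}) equals $N^2(A_1-g(y,z)g(y',z'))+N(A_2+A_3)$. Its modulus is thus at most $N^2(A_2+A_3)$.

\smallskip
\noindent{\it Proof of (\ref{simon}).} Let $\cL:=\sum_{u\in B}(S^1_u\,\partial/\partial S^2_u-S^2_u\,\partial/\partial S^1_u)$. This operator generates rotations of the spins in $B$, which preserve the product measure. Integrating $\cL(S^2_yS^1_z)=S^1_yS^1_z$ by parts, we get
\[
g(y,z)=\sum_{u\in B,\,v\notin B}J_{uv}\,\la S^2_yS^1_z\,(S^2_uS^1_v-S^1_uS^2_v)\ra .
\]
Discard the second product by Griffiths' first inequality, and bound the first by (\ref{negative}).

\smallskip
\noindent{\it Proof of (\ref{ward}).} By rotation invariance, $Ng(y,z)$ is the expectation of $S^1_y$ in the limit $H_z\to\infty$. By (\ref{dunlop}), this expectation increases when $H$ is sent to infinity at all the other vertices outside $B$. This proves the first inequality.

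Let $\la\cdot\ra^+$ be the measure which defines $\mu_B$. The same integration by parts, in the plane of the components $1$ and $N$, gives
\[
\mu_B(y)=\sum_{u\in B,\,v\notin B}J_{uv}\la S^N_yS^N_u\ra^+ .
\]
For every $H$ we have $\la S^N_yS^N_u\ra=\la V_y\cdot V_u\ra/N_2$, which is non-increasing in $H$ by (\ref{dunlop}). Hence $\la S^N_yS^N_u\ra^+\le g(y,u)$. \hfill$\Box$

\section{Proof of Propositions~\ref{p-necks} and \ref{p-memory}}\label{B}
Subsections \ref{B1}--\ref{B3} prove Proposition~\ref{p-necks}. Put $L:=h(x)$. We know that $g(x)\le Ce^{-c_1|x|}$ for some $c_1>0$, so there is nothing to prove when $t\cdot x\le c_1|x|/2$. We may therefore assume that $c|x|\le L\le|x|$ and that $L$ is large. It is then enough to discard sets of walks of weight at most $Ce^{-(|t|+c)L}$. Such sets are called \emph{negligible}. By (\ref{apriori}), a set of weight at most $Ce^{-cL}g(x)$ is negligible.

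By Lemma~\ref{l-length}, there is $M_1$ such that the walks with more than $M_1L$ steps are negligible. We consider only the other walks.

\subsection{Narrow slabs}\label{B1}
Let $K$ be large and $m:=\lfloor L/K\rfloor$. For $0\le i<m$, the $i$-th \emph{slab} is the set $\{|h-(i+\frac12)K|\le0.45K\}$. Its \emph{middle layer} is the set $\{|h-(i+\frac12)K|\le\frac12\}$. A step changes the height by at most $1$, so the walk visits every middle layer.

The walk makes at most $2M_1Km$ visits in total. Call a slab \emph{regular} if it receives at most $40M_1K$ visits. At most $m/20$ slabs are not regular. Call a regular slab \emph{narrow} if the visited vertices of its middle layer form a set of diameter at most $K^2$, and \emph{wide} otherwise.

\begin{lem}\label{l-narrow}
For $K$ large enough, the walks with fewer than $m/10$ narrow slabs are negligible.
\end{lem}
\begin{proof}{}
Such a walk has at least $m':=\lceil0.85m\rceil$ wide slabs. In each of them we select two sub-walks.

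The first crosses the slab and stays in it, so the heights of its ends differ by at least $0.9K-2$. It meets the middle layer at some vertex $y$. Since the slab is wide, some visited vertex $y'$ of the middle layer satisfies $|y-y'|>K^2/2$. The second sub-walk starts at $y'$ and stops just before leaving the slab. The heights of its ends differ by at least $0.45K-2$.

Both sub-walks make at most $40M_1K$ visits. So, for $K$ large, the $2m'$ selected sub-walks are at mutual distance at least $K/10$.

List their $4m'$ ends in the order of visit. The successive increments of this list, starting from $0$, have total $\ell^1$ norm at most $2M_1Km$. The number of possible lists is therefore at most
\[
2^{4dm'}\binom{2M_1Km+4dm'}{4dm'}\le K^{Cm}.
\]
Fix a list. Apply Lemma~\ref{l-extract}, then Lemma~\ref{l-decouple} with $\rho=K/10$ to each sub-walk $\pi_i$ in turn. The weight of the walks containing given $\pi_1,\dots,\pi_{2m'}$ is at most $C^m\prod_ip(\pi_i)$. Summing over $\pi_i$ gives the two-point function between its ends. By (\ref{apriori}) with $s=0.99$, the total weight is at most
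\[
K^{Cm}\exp\big(-0.99\,|t|\,m'(1.35K-4)\big),
\]
with $C$ independent of $K$. Since $0.99\times0.85\times1.35>1.13$, this is at most $Ce^{-1.1|t|L}$ when $K$ is large.
\end{proof}

\subsection{Approximate cone points}\label{B2}
Fix $K$ as above, and consider a walk with $n\ge m/10$ narrow slabs. Choose visited vertices $v_1,\dots,v_n$ in their middle layers, in increasing order of height. For $0\le i\le n$, let $A_i$ be the set of visited vertices between the $i$-th and the $(i+1)$-th of these layers, both included. The sets $A_0$ and $A_n$ are bounded by one layer only.

Each vertex of $A_i$ is joined to a bounding layer by a sub-walk contained in $A_i$. For $0<i<n$, some sub-walk contained in $A_i$ joins the two layers. So the diameter $D_i$ of $A_i$ is at most $2K^2$ plus three times the number of visits to $A_i$. Hence $\sum_iD_i\le M_2n$ for a constant $M_2$.

Put $M_0:=\max(4M_2,\sqrt d)$ and $Y_0:=\{y:|y|\le M_0h(y)\}$. Apply (\ref{maximal}) in both directions. At least $n/2$ indices $i$ satisfy
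\[
D_i+\dots+D_{i+k-1}\le M_0k\quad\text{and}\quad D_{i-1}+\dots+D_{i-k}\le M_0k\qquad\text{for all }k.
\]
For such an $i$ and for $y\in A_{i+k-1}$, we have $|y-v_i|\le M_0k$. If $k\ge2$, we also have $h(y-v_i)\ge(k-1)K-1\ge k$. The same argument applies below $v_i$. Thus at least $m/20$ of the vertices $v=v_i$ satisfy
\begin{equation}\label{near}
\omega\subset B(v,M_0)\cup(v+Y_0)\cup(v-Y_0).
\end{equation}

\subsection{Creation of necks}\label{B3}
Fix $\ell$ and put $Y^+:=\ell\be+Y$. If $y\in Y_0$, then $B(y,|y|/(3M_0))\subset Y$. Hence
\begin{equation}\label{room}
B\big(y,|y|/(6M_0)\big)\subset Y^+\qquad\text{for }y\in Y_0,\ |y|\ge6M_0\ell .
\end{equation}
Fix $\rho$ large in terms of $M_0$ and $\ell$. For each lattice point $y\in Y_0$ with $\rho<|y|\le\rho+1$, choose a walk from $\ell\be$ to $y$ contained in $Y^+\cap B(0,2\rho)$. To get one, go straight to $\lfloor\rho\rfloor\be$, then follow the segment from there to $y$ within distance $d$. This segment lies in $Y_0$ at height at least $(\rho-1)/M_0$, so (\ref{room}) applies. These walks and their reflections through the origin are called \emph{links}.

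Among the vertices satisfying (\ref{near}), we can keep $2\varepsilon_1L$ whose heights differ by at least $12M_0\rho$ from each other, from $0$ and from $L$. Here $\varepsilon_1>0$ is a constant. The balls $B(v,2\rho)$ around them are disjoint. So at least $\varepsilon_1L$ of these balls receive at most $(M_1+1)/\varepsilon_1$ visits. Call their centers \emph{admissible}.

\smallskip
\noindent{\scriptsize$\bullet$} {\it The modified walk.} Let $I$ be a set of $k$ admissible vertices. Delete from $\omega$ all its visits to the balls $B(v,\rho)$, $v\in I$. This leaves a sequence of arcs. By (\ref{near}), for each $v\in I$ an arc lies entirely in $v+Y_0$ or entirely in $v-Y_0$. The arcs are thus distributed into $k+1$ compartments, separated by the balls.

The walk can only return to a compartment through the ball by which it left. So if we list the arcs of one compartment in their original order, each of them ends next to the ball at which the following one starts. The first one starts next to the lower ball, or at $0$. The last one ends next to the upper ball, or at $x$.

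Define a walk $\omega^I$ from $0$ to $x$ as follows. It runs through the compartments in increasing order, and through the arcs of each compartment in their original order. Two consecutive arcs of one compartment are joined, at the relevant $v$, by two links which meet at $v+\ell\be$ or at $v-\ell\be$. To pass to the next compartment, it follows a link to $v-\ell\be$, goes straight to $v+\ell\be$, and follows another link.

By (\ref{room}), the part of $\omega^I$ before this straight segment lies in $v-Y^+$ and the part after it lies in $v+Y^+$. This includes the modifications made at the other points $v'$ of $I$, because $v'\in v\pm Y_0$ and $|v'-v|\ge12M_0\rho$. So each $v\in I$ is the center of a straight stretch of $\omega^I$.

The numbers of visits of $\omega$ and $\omega^I$ differ only in the balls $B(v,2\rho)$, where both are bounded. By (\ref{lip}),
\begin{equation}\label{cost}
p(\omega)\le C^kp(\omega^I).
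\end{equation}

\noindent{\scriptsize$\bullet$} {\it Counting the preimages.} Let $(z,z+\be)$ be a cut of $\omega^I$ with $z$ at distance at least $12M_0\rho$ from $I$. For $v\in I$ we have $z\in v\pm Y_0$. By (\ref{room}), the ball $B(v,2\rho)$ lies in $z-Y$ or in $z+\be+Y$, and it contains the steps deleted at $v$. So $\omega$ crosses the edge $\{z,z+\be\}$ exactly once, and each of its other steps lies in one of these two cones. Hence this edge is also a cut of $\omega$.

Suppose that $\omega$ has at most $k$ straight stretches. By what precedes, $\omega^I$ has at most $Ck$ of them. So, given $\omega^I$, there are at most $2^{Ck}$ possibilities for $I$. Given $\omega^I$ and $I$, we recover $\omega$ from a bounded amount of data at each ball. These data are the visits which are ends of arcs, the deleted sub-walks, and the arcs which these sub-walks joined.

Let $X$ be the total weight of the walks under consideration which have at most $k$ straight stretches. Summing (\ref{cost}) over $\omega$ and $I$, we get
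\[
(\varepsilon_1L/k)^k\,X\le\binom{\lceil\varepsilon_1L\rceil}{k}X\le C_1^k\,g(x).
\]
With $k:=\lfloor\varepsilon_1L/(eC_1)\rfloor$ we obtain $X\le e^{-k}g(x)$. These walks are negligible.

\smallskip
\noindent{\scriptsize$\bullet$} {\it The radii.} Every remaining walk has at least $cL$ disjoint straight stretches, whose inner vertices are visited once. Given the walk and all the other radii, such a stretch is a neck with probability at least a positive constant. This follows from (\ref{lip}) and from $m_1([1-\delta/2,1])>0$. So the number of necks among these stretches dominates a binomial variable, and it is at least $c'L$ except with probability $Ce^{-cL}$. This proves Proposition~\ref{p-necks}. \hfill$\Box$

\subsection{Proof of Proposition~\ref{p-memory}}
By enlarging $C$, we may assume that $u$ is large. Let $z_1,\dots,z_u$ be the centers of the necks, in increasing order of height. Let $o$ be the first vertex of $\gamma_k$, and put $\rho:=M(u+1)$. The pieces $\gamma_{k-j},\dots,\gamma_k$ lie in $B(o,\rho)$. Since the necks are disjoint, $2\ell u\le\rho$ and $h(z_{i+1}-z_i)\ge2\ell/\sqrt d$. Define the sets of vertices
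\[
D:=\{y:\ h(y)>h(z_1),\ |y-o|\le4\rho\},\qquad B_i:=\{y:\ h(y)>h(z_i),\ |y-o|\le2\rho+(u-i)\ell\}.
\]
The sets $B_i$ decrease with $i$, and $B_{i+1}$ is at distance at least $\ell/\sqrt d$ from the complement of $B_i$. Put $i_0:=\lceil u/2\rceil$.

For a radius field $P$ as in the definition of $q^k_j$, write the logarithm of the corresponding ratio by (\ref{interp}). The sum runs over at most $2d\rho$ edges, all inside $B_{u-1}$. The support of $P$ does not meet $D$. So neither the coefficients nor the restriction of $J^s$ to the edges inside $D$ depend on $P$. No edge of $\partial D$ meets $B_{i_0}$, and $|\partial D|\le C\rho^d$. By Lemma~\ref{l-screen}, it is therefore enough to prove that
\begin{equation}\label{goal}
g_J(y,z)\le Ce^{-cu}\qquad(y\in B_{u-1},\ z\notin B_{i_0})
\end{equation}
for every coupling $J$ which agrees with $J^s$ inside $D$. Indeed, the logarithms for two choices of $P$ then differ by at most $C\rho^{d+1}e^{-cu}$, and one of these choices gives $q^k$.

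Let $i_0\le i\le u-2$, and let $v\in B_i$ be an end of an edge of $\partial B_i$. The distance from $v$ to the complement of $D$ is at least $cu$. By the definition of a neck, each weak edge inside $D$ has an end in
\[
B(o,\rho)\cap\big((z_i+Y^+)\cup(z_i-Y^+)\big).
\]
If $|v-o|\ge2\rho-1$, the distance from $v$ to this set is at least $\rho-1$. Otherwise $0<h(v-z_i)\le1$. Every $y\in Y^+$ satisfies $h(y)\ge\ell/\sqrt d$ and $h(y)\ge|y|/(2M_0)$. So in this second case the distance is at least $c_2(\ell+|v-z_i|)-1$, where $c_2$ depends only on $M_0$ and $d$.

Let $y\in B_{i+1}$. Summing over the vertices $v$ just considered, Lemma~\ref{l-decay} gives
\[
2d\beta\sum_vg_J(y,v)\le C\sum_{|v-y|\ge\ell/\sqrt d-1}e^{-c|v-y|}+C\sum_{v\in\Z^d}e^{-c\,c_2(\ell+|v-z_i|)}+C\rho^de^{-cu}.
\]
Choose $\ell$ so large that the first two terms add up to at most $1/4$. This choice does not depend on $M$. The last term is at most $1/4$ when $u$ is large.

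Finally let $\eta_i$ be the supremum of $g_J(y,z)$ over $y\in B_i$ and $z\notin B_{i_0}$. The edges of $\partial B_i$ are inside $B_{i-1}$. So (\ref{simon}) with $B=B_i$ gives $\eta_{i+1}\le\eta_{i-1}/2$ for $i_0\le i\le u-2$. Hence $\eta_{u-1}\le C2^{-u/4}$, which is (\ref{goal}). \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{as}
{\sc Aizenman M., Simon B.} {\em Local Ward identities and the decay of correlations in ferromagnets.} Comm. Math. Phys. {\bf 77} (1980) 137--143.

\bibitem{ak}
{\sc Aoun Y., Khettabi K.} {\em Non-perturbative finite connectivities in supercritical Bernoulli percolation on $\Z^d$ with $d\ge3$.} arXiv:2610.08682 (2026).

\bibitem{bab}
{\sc Babillot M.} {\em Th\'eorie du renouvellement pour des cha\^{\i}nes semi-markoviennes transientes.} Ann. Inst. H. Poincar\'e B {\bf 24} (1988) 507--569.

\bibitem{bri}
{\sc Bricmont J.} {\em The Gaussian inequality for multicomponent rotators.} J. Stat. Phys. {\bf 17} (1977) 289--300.

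\bibitem{bf}
{\sc Bricmont J., Fr\"ohlich J.} {\em Statistical mechanical methods in particle structure analysis of lattice field theories. II.} Comm. Math. Phys. {\bf 98} (1985) 553--578.

\bibitem{bfs}
{\sc Brydges D., Fr\"ohlich J., Spencer T.} {\em The random walk representation of classical spin systems and correlation inequalities.} Comm. Math. Phys. {\bf 83} (1982) 123--150.

\bibitem{ci}
{\sc Campanino M., Ioffe D.} {\em Ornstein--Zernike theory for the Bernoulli bond percolation on $\Z^d$.} Ann. Probab. {\bf 30} (2002) 652--682.

\bibitem{civ03}
{\sc Campanino M., Ioffe D., Velenik Y.} {\em Ornstein--Zernike theory for finite range Ising models above $T_c$.} Probab. Theory Related Fields {\bf 125} (2003) 305--349.

\bibitem{civ08}
{\sc Campanino M., Ioffe D., Velenik Y.} {\em Fluctuation theory of connectivities for subcritical random cluster models.} Ann. Probab. {\bf 36} (2008) 1287--1321.

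\bibitem{cff}
{\sc Comets F., Fern\'andez R., Ferrari P. A.} {\em Processes with long memory: regenerative construction and perfect simulation.} Ann. Appl. Probab. {\bf 12} (2002) 921--943.

\bibitem{dun}
{\sc Dunlop F.} {\em Correlation inequalities for multicomponent rotators.} Comm. Math. Phys. {\bf 49} (1976) 247--256.

\bibitem{fkg}
{\sc Fortuin C. M., Kasteleyn P. W., Ginibre J.} {\em Correlation inequalities on some partially ordered sets.} Comm. Math. Phys. {\bf 22} (1971) 89--103.

\bibitem{fh}
{\sc Fribergh A., Hammond A.} {\em Mass gap for finite connections in supercritical percolation.} arXiv:2611.31981 (2026).

\bibitem{gin}
{\sc Ginibre J.} {\em General formulation of Griffiths' inequalities.} Comm. Math. Phys. {\bf 16} (1970) 310--328.

\bibitem{gh}
{\sc Guibourg D., Herv\'e L.} {\em Multidimensional renewal theory in the non-centered case. Application to strongly ergodic Markov chains.} arXiv preprint, October 2011.

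\bibitem{kes}
{\sc Kesten H.} {\em On the number of self-avoiding walks.} J. Math. Phys. {\bf 4} (1963) 960--969.

\bibitem{kpv}
{\sc Kunz H., Pfister C.-E., Vuillermot P.-A.} {\em Inequalities for some classical spin vector models.} J. Phys. A {\bf 9} (1976) 1673--1683.

\bibitem{ns}
{\sc Ney P., Spitzer F.} {\em The Martin boundary for random walk.} Trans. Amer. Math. Soc. {\bf 121} (1966) 116--132.

\bibitem{oai}
{\sc OpenAI.} {\em Exact mass asymptotics for the two-dimensional $O(4)$ lattice model.} Preprint, github.com/openai/math (2026).

\bibitem{oz}
{\sc Ornstein L. S., Zernike F.} {\em Accidental deviations of density and opalescence at the critical point of a single substance.} Proc. Acad. Sci. Amsterdam {\bf 17} (1914) 793--806.

\bibitem{ott}
{\sc Ott S.} {\em Sharp asymptotics for the truncated two-point function of the Ising model with a positive field.} Comm. Math. Phys. {\bf 374} (2020) 1361--1387.

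\bibitem{ov}
{\sc Ott S., Velenik Y.} {\em Potts models with a defect line.} Comm. Math. Phys. {\bf 362} (2018) 55--106.

\bibitem{ov-survey}
{\sc Ott S., Velenik Y.} {\em Asymptotics of correlations in the Ising model: a brief survey.} arXiv:1905.06207 (2019).

\bibitem{pl}
{\sc Paes-Leme P. J.} {\em Ornstein--Zernike and analyticity properties for classical lattice spin systems.} Ann. Physics {\bf 115} (1978) 367--387.

\bibitem{pre}
{\sc Preston C. J.} {\em A generalization of the FKG inequalities.} Comm. Math. Phys. {\bf 36} (1974) 233--241.

\bibitem{sim}
{\sc Simon B.} {\em Correlation inequalities and the decay of correlations in ferromagnets.} Comm. Math. Phys. {\bf 77} (1980) 111--126.

\end{thebibliography}
\end{document}
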